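\documentclass[a4paper]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\BV}{\mathsf{BV}}
\newcommand{\Com}{\mathsf{Com}}
\newcommand{\Feyn}{\mathrm{Feyn}}
\newcommand{\HMod}{\mathrm{HMod}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\ep}{\epsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Low degree cohomology of the BV graph complex and the top cohomology of the handlebody group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in genus $g\geq 2$ the Feynman transform of the cyclic cooperad $\BV^*$ has no cohomology of positive weight in degrees $\leq 2g$. This determines the two highest rational cohomology groups of the handlebody group in every genus. The group in degree $4g-5$ is zero, and the group in degree $4g-6$ is dual to the degree $g$ part of the Grothendieck--Teichm\"uller Lie algebra. Together with the Deligne--Drinfeld conjecture, now a theorem, this gives a closed formula for its dimension.
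\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Feynman transform \cite{GK} of the dual $\BV^*$ of the Batalin--Vilkovisky operad is a complex of graphs whose vertices carry cohomology classes of the framed little disks operad. Twice the total degree of these classes is a second grading, the \emph{weight}. The interest of this complex comes from the handlebody groups $\HMod_{g,n}$, the mapping class groups of a genus $g$ handlebody with $n$ marked points on its boundary. We write $\HMod_g$ for $n=0$. All (co)homology is rational.

\begin{thm}[{\cite{Gi}, \cite[Theorem 1.1]{BBW}, \cite[Theorem 1.2]{W2}}]\label{thm:duality}
For $2g+n\geq 3$ there is an isomorphism
\[
H^k\big(\Feyn(\BV^*)(\!(g,n)\!)\big)\cong H_{6g-6+2n-k}(\HMod_{g,n}).
\]
Weight $W$ on the left corresponds to weight $6g-6+2n-W$ on the right.
\end{thm}

The group $\HMod_g$ has virtual cohomological dimension $4g-5$ \cite{Hi}. This raises a basic question.
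\medskip

Question: What are the highest cohomology groups of $\HMod_g$?
\medskip

Earlier work treats one weight at a time. The weight $0$ part of $\Feyn(\BV^*)$ is Kontsevich's commutative graph complex. From it Hainaut and Petersen \cite{HP} obtained a copy of the Grothendieck--Teichm\"uller Lie algebra $\grt_1$ inside $\bigoplus_g H_{4g-6}(\HMod_g)$. Borinsky, Br\"uck and Willwacher \cite{BBW} computed the weight $2$ part, and left open whether $H^{4g-5}(\HMod_g)$ vanishes. Such computations give lower bounds only, since the number of weights that could contribute to either degree grows linearly with $g$. In this paper we control all weights at once.

\subsection{Results about the Feynman transform of \texorpdfstring{$\BV^*$}{BV*}}

\begin{thm}\label{thm:main}
Let $g\geq 2$. For all $W>0$ and all $k\leq 2g$ we have
\[
\gr_W H^k\big(\Feyn(\BV^*)(\!(g,0)\!)\big)=0.
\]
\end{thm}

The range cannot be enlarged for all $g$. In genus $2$ the weight $4$ part has Euler characteristic $-1$ \cite[Section 9]{BBW}, which forces a class in degree $5$.

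\subsection{Corollaries for the handlebody groups}
Let $(\grt_1)_g$ be the part of $\grt_1$ spanned by Lie polynomials of degree $g$, and let $\Mod_g$ be the mapping class group of the boundary surface.

\begin{cor}\label{cor:hbdy}
Let $g\geq 2$.
\begin{enumerate}
\item $H^{4g-5}(\HMod_g)=0$.
\item $H_{4g-6}(\HMod_g)\cong(\grt_1)_g$.
\item The map $H_{4g-6}(\HMod_g)\to H_{4g-6}(\Mod_g)$ is injective. Its image consists exactly of the top weight classes of Chan--Galatius--Payne \cite{CGP}.
\end{enumerate}
\end{cor}

Part (1) is the handlebody version of the vanishing theorem of \cite{CFP,MSS} for $\Mod_g$. Part (2) is the main consequence. It says that the classes of Hainaut and Petersen are the entire homology in their degree.

The Deligne--Drinfeld conjecture states that $\grt_1$ is freely generated by one element in each odd degree $\geq3$. Brown \cite{Br} proved the lower bound on dimensions, and the upper bound was proved recently in \cite{OAI}; see also \cite{W3}. Only the next statement uses this.

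\begin{cor}\label{cor:dim}
Let $P_1=0$, $P_2=2$, $P_3=3$ and $P_d=P_{d-2}+P_{d-3}$, and let $\mu$ be the M\"obius function. For $g\geq3$,
\[
\dim H^{4g-6}(\HMod_g)=\frac1g\sum_{d\mid g}\mu(g/d)\,P_d .
\]
\end{cor}

\begin{center}
\begin{tabular}{c|ccccccccccccccc}
$g$&2&3&4&5&6&7&8&9&10&11&12&13&14&15&16\\\hline
$\dim H^{4g-6}(\HMod_g)$&0&1&0&1&0&1&1&1&1&2&2&3&3&4&5
\end{tabular}
\end{center}
\smallskip

We do not determine the cohomology in degrees below $4g-6$, nor the lower weights of $H^{4g-6}(\Mod_g)$.

\subsection{Method of proof}
A graph of large weight can have many vertices of positive weight. Using the weight derivation, we first reduce to complexes in which one of them is singled out (Section \ref{sec:special}). A decoration of degree $i$ at this vertex depends on at most $2i$ half-edges. We move all other half-edges away from it (Section \ref{sec:move}). The remaining vertices, whatever their weights, can then be controlled by Harer's bound on the cohomological dimension. This gives vanishing below degree $2g$, and leaves two explicit families of candidates in degree $2g$ (Section \ref{sec:bound}). Section \ref{sec:border} rules these out.

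Several tools come from earlier work. Graph complexes with one vertex decorated by a functor on finite sets were studied in \cite{CLPW}. The isomorphism in Section \ref{sec:move} extends the reattachment map of Turchin and Willwacher \cite{TW} (compare also \cite{PW}) to graphs with tadpoles and with $\BV^*$-decorations. Lemma \ref{lem:legs} is a version of a standard argument from \cite{LV}.

\section{Recollections and setup}

\subsection{Basic notation}
We follow the conventions of \cite[Section 2]{BBW}. Write $B=\BV^*$, and $B_i$ for its part of degree $i$ and weight $2i$. A vertex is \emph{plain} if its decoration has weight $0$. The complex $\Feyn(B)(\!(g,n)\!)$ is spanned by connected $B$-decorated graphs of loop order $g$ with $n$ legs. Plain vertices are at least trivalent, and the others are at least bivalent. Tadpoles, that is, edges from a vertex to itself, are allowed.

Edges have degree $1$. They are ordered, and reordering multiplies a graph by the sign of the permutation. A newly created edge is always placed first. The differential $d_s$ splits vertices by the cocomposition, and discards terms that violate the valence conditions.

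We use the following fact \cite[Lemma 2.1]{BBW}. Let $V=V_1\oplus V_2$ be a complex with subcomplex $V_2$, and let $f\colon V_1\to V_2$ be the off-diagonal part of the differential. Then $H(V)$ is the sum of the kernel and the cokernel of the map that $f$ induces on cohomology. In particular, $V$ is acyclic if $f$ is bijective.

\subsection{The cooperad \texorpdfstring{$\BV^*$}{BV*} as a functor on finite sets}\label{sec:BV}
For a finite set $S$ with $|S|\geq2$, the algebra $B(S)$ is the cohomology of the space of genus zero surfaces with parametrized boundary circles labeled by $S$. We put $B(S)=\Q$ for $|S|\leq 1$. This algebra is generated by the degree $1$ classes $E_{ab}=E_{ba}$ of \cite[Section 6.2]{BBW}, where $a,b\in S$ and $E_{aa}=0$.

Any map $f\colon S\to S'$ induces an algebra map with
\[
f_*E_{ab}=E_{f(a)f(b)}.
\]
It comes from gluing to each circle $s'\in S'$ a fixed genus zero surface with further boundary circles $f^{-1}(s')$. The cocomposition for $S=S_1\sqcup S_2$ is the algebra map
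\begin{equation}\label{eq:cocomp}
E_{ab}\mapsto \pi_{1*}E_{ab}\otimes1+1\otimes\pi_{2*}E_{ab},
\end{equation}
where $\pi_1$ collapses $S_2$ to a new point and $\pi_2$ collapses $S_1$.

Given an extra point $0$, put $\omega_{ab}=\frac12(E_{ab}-E_{0a}-E_{0b})$ for $a,b\in S$, allowing $a=b$. These are the usual generators of the cohomology of the framed little disks. Thus $B(S\sqcup\{0\})$ is the free graded commutative algebra on the $\omega_{ab}=\omega_{ba}$ modulo the Arnold relations
\begin{equation}\label{eq:arnold}
\omega_{ab}\omega_{bc}+\omega_{bc}\omega_{ca}+\omega_{ca}\omega_{ab}=0\qquad(a,b,c\text{ distinct}).
\end{equation}
A map $f$ fixing $0$ sends $\omega_{ab}$ to $\omega_{f(a)f(b)}$.

\subsection{Harer's bound}
The graphs below may have legs and distinguished vertices. All other vertices are called \emph{internal}. They are decorated by $B$ and obey the valence conditions above. From now on legs count as edges, also for the degree. We define the \emph{complexity} and the \emph{excess} of a graph by
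\[
c=\#\{\text{edges}\}-\#\{\text{internal vertices}\},\qquad e=\text{degree}-2c .
\]
The \emph{inner weight} is the total weight of the internal vertices. In the complexes defined below, the differential preserves complexity and inner weight, and raises the excess by one. The part of fixed complexity and inner weight is finite dimensional, so there are no convergence issues for spectral sequences.

Let $G(h,m)$ be $\Feyn(B)(\!(h,m)\!)$ with the legs counted as edges. In $G(0,2)$ we also allow the graph that consists of a single edge. Every graph in $G(h,m)$ has complexity $h+m-1$.

\begin{lemma}\label{lem:harer}
A nonzero homogeneous class in $H(G(h,m))$ satisfies:
\begin{enumerate}
\item $e\geq1$ if $m=0$;
\item $e=-1$ if $h=0$ and the weight is $0$;
\item $e\geq0$ in all other cases.
\end{enumerate}
\end{lemma}
\begin{proof}
A class of degree $k$ in $\Feyn(B)(\!(h,m)\!)$ has $e=k-2h-m+2$.

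Let $h\geq1$ and $(h,m)\neq(1,0)$. The group $\HMod_{h,m}$ is a subgroup of the mapping class group of its boundary. By Harer \cite{Ha}, its virtual cohomological dimension is therefore at most $4h-4+m$, and at most $4h-5$ if $m=0$. Theorem \ref{thm:duality} gives $k\geq2h-2+m$ and $k\geq 2h-1$, respectively. For $(h,m)=(1,0)$ we have $e=k\geq1$.

For $h=0$ and $m\geq3$, the weight $2i$ cohomology lies in degree $m-3+i$, by \cite{DCV}; see \cite[Section 3.3]{BBW}. Hence $e=i-1$. Finally, $G(0,2)$ is spanned by strings of $i\geq0$ bivalent vertices, and these have $e=2i-1$.
\end{proof}

\section{Graph complexes with one special vertex}\label{sec:special}

\subsection{Modules}
By a \emph{module} we mean a functor $M$ from finite sets to finite dimensional graded vector spaces. Each $B_i$ is a module. We call $M$ \emph{split} if
\[
M(S)=\bigoplus_{J\subset S}\widetilde M(J)
\]
for a functor $\widetilde M$ on finite sets and surjections, such that $f_*$ acts on the summand indexed by $J$ through the surjection $J\to f(J)$. Elements of that summand have \emph{support} $J$. We say that $M$ has \emph{width} $\leq j$ if $\widetilde M(J)=0$ for $|J|>j$.

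\begin{enumerate}
\item For a finite set $J$, let $\Theta_J(S)$ be spanned by the injections $J\to S$, in degree $0$. A map acts by composition, and by zero if the composite is not injective. The module $\Theta_\emptyset$ is the constant module $\Q$.
\item For $p\geq1$, let $\partial^pB_i(S)=B_i(S\sqcup\{0,\dots,p-1\})$. The support of a monomial in the $\omega_{ab}$ is the set of elements of $S$ among its indices. The relations \eqref{eq:arnold} are homogeneous for the support, so $\partial^pB_i$ is split, of width $\leq2i$.
\end{enumerate}
A split module of width $\leq j$, concentrated in degree $i$, is filtered by the size of the support. Each graded piece is a direct summand of a sum of copies of $\Theta_J[-i]$, with $|J|\leq j$.

\subsection{The complex \texorpdfstring{$F(M)$}{F(M)}}
Let $F(M)$ be spanned by connected graphs without legs that have one distinguished vertex, called \emph{special}. The special vertex may have any valence, and is decorated by an element of $M(S)$, where $S$ is its set of half-edges. The complexity of such a graph is its loop order.

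The differential is $d_s+d_M$, where $d_s$ splits internal vertices. The operator $d_M$ is a sum over the subsets $T\subset S$ with $|T|\geq2$. It moves $T$ to a new plain vertex, joins that vertex to the special one by a new edge, and applies to the decoration the map that collapses $T$ to the new half-edge. The functor $M\mapsto F(M)$ is exact.

\begin{lemma}\label{lem:retract}
Fix $g\geq2$. Suppose that, for every $i\geq1$, the complex $F(B_i)$ has no cohomology of complexity $g$ and excess $\leq0$. Then Theorem \ref{thm:main} holds in genus $g$.
\end{lemma}
\begin{proof}
Let $C$ be spanned by the graphs of $\gr_W\Feyn(B)(\!(g,0)\!)$ with one vertex marked. When the marked vertex is split, we sum over the two ways of passing on the mark. Summing over all markings is a chain map $\gr_W\Feyn(B)(\!(g,0)\!)\to C$.

In the other direction, forget the mark and multiply by the weight of the marked vertex. This is a chain map because weights add under cocomposition. The composite of the two maps is multiplication by $W\neq0$.

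The second map kills the subcomplex $C_0$ in which the marked vertex is plain. Hence $\gr_W\Feyn(B)(\!(g,0)\!)$ is a retract of $C/C_0$. Filter $C/C_0$ by the weight $2i$ of the marked vertex. In the associated graded complex only plain vertices split off from the marked one. So the $i$-th graded piece is the part of $F(B_i)$ of complexity $g$ and inner weight $W-2i$, and excess $\leq 0$ means degree $\leq 2g$.
\end{proof}

\section{Moving half-edges off the special vertex}\label{sec:move}

\subsection{A second distinguished vertex}
Let $M$ be split. Let $L(M)$ be spanned by possibly disconnected graphs without legs that have two distinguished vertices: a special vertex decorated by $M$, and an undecorated vertex $o$ of any valence. On $L(M)$ consider the operator
\[
d=d_s+d_M+d_o+d_\tau ,
\]
where the two new terms are as follows.
\begin{itemize}
\item $d_o$ is a sum over the sets $T$ of at least two half-edges at $o$. It moves $T$ to a new plain vertex, joined to $o$ by a new edge.
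\item $d_\tau$ is a sum over the nonempty sets $T$ of half-edges at $o$. It moves $T$ to a new plain vertex, which carries a new tadpole.
\end{itemize}

Let $\Gamma$ be a graph as above, except that one half-edge $h$ is not attached to any vertex. The valence conditions are required to hold without $h$. For any vertex $u$, let $\Gamma_u$ be obtained by attaching $h$ to $u$ and pushing the decoration of $u$ forward along the inclusion of sets of half-edges. Let $R\subset L(M)$ be the span of all sums $\sum_u\Gamma_u$.

\begin{lemma}\label{lem:R}
We have $dR\subset R$.
\end{lemma}
\begin{proof}
Define $d\Gamma$ by the same rules as above, ignoring $h$. By \eqref{eq:cocomp} and the functoriality of $M$, attaching $h$ is compatible with splitting vertices. So the difference
\[
d\sum_u\Gamma_u-\sum_u(d\Gamma)_u
\]
consists of the terms in which $h$ ends up at a vertex that would be forbidden without it. These are:
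\begin{enumerate}
\item for each attached half-edge $k$, the term in which $h$ and $k$ are split off to a new trivalent plain vertex;
\item the term of $d_\tau$ with $T=\{h\}$.
\end{enumerate}
Consider an edge $\{k,k'\}$ not containing $h$. The terms (1) for $k$ and for $k'$ both subdivide this edge and attach $h$ to its midpoint. They order the two halves in opposite ways, so they cancel.

There remain the term (1) for the other half $k$ of the edge of $h$, and the term (2). Both replace that edge by a stem ending in a tadpole. The new edge is the stem in the first term and the tadpole in the second. So they cancel as well.
\end{proof}

Consider two subspaces of $L(M)$, both preserved by $d$.
\begin{itemize}
\item $L'(M)$ is spanned by the graphs in which $o$ is isolated. As a complex,
\begin{equation}\label{eq:Lprime}
L'(M)\cong F(M)\otimes\Sym\Big(\bigoplus_hG(h,0)\Big).
\end{equation}
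\item $Z(M)$ is spanned by the graphs in which every half-edge at the special vertex lies in the support of its decoration.
\end{itemize}

\begin{prop}\label{prop:move}
The space $Z(M)$ is a complex, isomorphic to $L'(M)$. The isomorphism preserves degree, complexity and inner weight. In particular, $F(M)$ is a direct summand of $Z(M)$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:R} it suffices to show that both subspaces project isomorphically onto $L(M)/R$. Replace every half-edge at $o$ by minus the sum of its attachments to all other vertices. This defines a map $L(M)\to L'(M)$. It is the identity on $L'(M)$, is congruent to the identity modulo $R$, and kills $R$. So it inverts the projection.

For $Z(M)$, do the same with the half-edges at the special vertex that lie outside the support. These can be detached in a unique way because $M$ is split.
\end{proof}

\subsection{The blown-up picture}
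Put $Z(J)=Z(\Theta_J)$. In this complex $d_M=0$. We draw its graphs with both distinguished vertices removed. The half-edges at the special vertex become \emph{hairs} labeled by $J$, and those at $o$ become unlabeled \emph{$\ep$-legs}. The word \emph{component} always refers to this picture, and juxtaposition means disjoint union. We name some components.
\begin{itemize}
\item $t_a$ is a single edge, with the hair $a$ at one end and an $\ep$-leg at the other.
\item $D_a=d_\tau t_a$ is the hair $a$ attached to a trivalent plain vertex with a tadpole.
\item $Y(a,b,c)$ is a trivalent plain vertex whose three edges end in $a,b,c$. Each end is a hair or an $\ep$-leg.
\end{itemize}
The \emph{defect} of a graph in $Z(J)$ is
\[
\delta=e+\tfrac12|J|.
\]
It is additive over components. An edge joining two hairs has defect $0$, while $\delta(t_a)=-\frac12$ and $\delta(D_a)=\frac12$.

\section{A degree bound}\label{sec:bound}

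\subsection{Removing \texorpdfstring{$\ep$}{epsilon}-legs}
Let $Z^0(J)$ be the part of $Z(J)$ of inner weight $0$. Let $A(J)\subset Z^0(J)$ be the subcomplex of graphs without $\ep$-legs. Then
\[
A^+(J)=A(J)\oplus\bigoplus_{a\in J}t_a\,A(J\setminus\{a\})
\]
is also a subcomplex.

\begin{lemma}\label{lem:legs}
\begin{enumerate}
\item The inclusion $A^+(J)\subset Z^0(J)$ is a quasi-isomorphism.
\item The graphs in $F(\Q)$ whose special vertex has valence $\geq2$, or is univalent with a plain neighbor, span an acyclic subcomplex.
\end{enumerate}
\end{lemma}
\begin{proof}
For (2), we also call the half-edges at the special vertex $\ep$-legs. In both cases we must show that a complex $U_{\geq2}\oplus U_1$ is acyclic. Here $U_{\geq2}$ is spanned by the graphs with at least two $\ep$-legs, and the subcomplex $U_1$ by those with a single $\ep$-leg, attached to a plain vertex. Let $f\colon U_{\geq2}\to U_1$ be the off-diagonal part of the differential.

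Let $f_0$ join all $\ep$-legs at a new plain vertex carrying one new $\ep$-leg. This map is bijective, and its inverse contracts that leg. In case (2) we have $f=f_0$ and are done.

In case (1), $f$ also contains the terms of $d_\tau$ in which $T$ consists of all $\ep$-legs but one. Count tadpoles, including those at $o$. The map $f_0$ preserves this number. The additional terms increase it, unless the omitted $\ep$-leg belongs to a tadpole at $o$. In that case the term equals $-f_0$, since it differs from $f_0$ by exchanging two edges.

A nonzero graph has at most one tadpole at $o$, and such a tadpole has two ends. So $f_0^{-1}f$ is triangular with diagonal entries $1$ and $1-2=-1$. Hence $f$ is bijective.
\end{proof}

\subsection{Inner weight zero}
A \emph{matching} is a graph all of whose components are edges joining two hairs.

\begin{prop}\label{prop:zero}
The cohomology of $Z^0(J)$ has defect $\geq0$. Its part of defect $0$ is spanned by cocycles of the following two types:
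\begin{enumerate}
\item[(I)] matchings of $J$;
\item[(II)] products $(t_aD_b-t_bD_a)\,y$, where $y$ is a matching of $J\setminus\{a,b\}$.
\end{enumerate}
\end{prop}
\begin{proof}
By the K\"unneth formula, $H(A(J))$ has a basis of products of weight $0$ classes in the complexes $G(h,m)$. By Lemma \ref{lem:harer}, each factor has defect $\geq\frac12$, unless it is an edge joining two hairs. The weight $0$ part of $G(1,1)$ is spanned by $D_a$, so $D_a$ is one of the possible factors.

The off-diagonal part of the differential on $A^+(J)$ sends $t_ay$ to $D_ay$. On cohomology it therefore sends basis elements to basis elements. Its cokernel is spanned by products of classes, and those of defect $0$ are matchings. Its kernel is spanned by the elements $(t_aD_b-t_bD_a)y$, where $y$ is a product of classes on the remaining hairs. Such an element has defect $\delta(y)$. The claim now follows from Lemma \ref{lem:legs}(1).
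\end{proof}

\subsection{Positive inner weight}

\begin{prop}\label{prop:bound}
Let $w\geq0$.
\begin{enumerate}
\item If $w>0$, the cohomology of $Z(J)$ in inner weight $w$ has defect $\geq\frac12$.
\item Let $M$ be split, of width $\leq j$, and concentrated in degree $i$. The cohomology of $Z(M)$ and of $F(M)$ in inner weight $w$ has excess $\geq i-\frac j2$. The inequality is strict if $w>0$.
\end{enumerate}
\end{prop}
\begin{proof}
For a given $w$, part (2) follows from part (1), or from Proposition \ref{prop:zero} if $w=0$. Indeed, filter $M$ by the size of the support and use Proposition \ref{prop:move}. We prove (1) by induction on $w$, assuming both parts for all smaller inner weights. Throughout, only inner weights $\leq w$ are considered.

\smallskip
\emph{Step 1. In positive inner weight, the cohomology of $Z(\emptyset)$ has excess $\geq1$.}

By Proposition \ref{prop:move}, equation \eqref{eq:Lprime} and Lemma \ref{lem:harer}(1), it suffices to prove this for $F(\Q)$, whose weight $0$ cohomology is spanned by the isolated vertex by Lemma \ref{lem:legs}(2). By the same lemma, in positive weight we may pass to the quotient spanned by the graphs whose special vertex is univalent, with a neighbor $u$ of positive weight.

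Filter this quotient by the weight $2i$ of $u$. Delete the special vertex, label its edge by $0$ in the decoration of $u$, and declare $u$ special. This identifies the $i$-th graded piece with $F(\partial^1 B_i)$. The identification preserves the complexity, lowers the degree by one, and lowers the inner weight by $2i$. By induction, the cohomology of $F(\partial^1 B_i)$ has excess $\geq0$ in the relevant inner weights. This proves Step 1.

\smallskip
\emph{Step 2. A spectral sequence.}

Call a component \emph{light} if its weight is $0$, and \emph{heavy} otherwise. Let $P(J')\subset Z(J')$ be the subcomplex of graphs that consist of one heavy component. Filter it by the number of $\ep$-legs. The graded pieces are direct summands of the positive weight parts of the complexes $G(h,m)$. By Lemma \ref{lem:harer}, the cohomology of $P(J')$ has excess $\geq0$, and hence
\begin{equation}\label{eq:heavy}
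\delta\geq\tfrac12|J'|\quad\text{on }H(P(J')).
\end{equation}

The differential of $Z(J)$ may unite components, but never separates them. Every light component has positive complexity. We may therefore filter $Z(J)$ first by the total complexity of the light components, and then by the number of heavy components. Neither number increases under the differential, and any term that unites a heavy component with another component decreases one of them.

The associated graded complex is thus a sum of products of one factor $Z^0(J_0)$ with factors $P(J_1),\dots,P(J_r)$. Here $J=J_0\sqcup\dots\sqcup J_r$, some of the sets may be empty, and the heavy factors are unordered. By Proposition \ref{prop:zero} and \eqref{eq:heavy}, the cohomology of every factor has defect $\geq0$.

\smallskip
\emph{Step 3. Heavy components without hairs.}

Take $J=\emptyset$, so that defect and excess agree. In positive weight, $P(\emptyset)$ is the smallest step of our filtration. By Step 2, the quotient $Z(\emptyset)/P(\emptyset)$ has no cohomology of excess $-1$. So the excess $0$ cohomology of $P(\emptyset)$ injects into that of $Z(\emptyset)$, and it vanishes by Step 1.

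Together with \eqref{eq:heavy}, this shows that every heavy factor in Step 2 has cohomology of defect $\geq\frac12$. In positive inner weight there is at least one heavy factor, and (1) follows.
\end{proof}

\section{The borderline case and proof of Theorem \ref{thm:main}}\label{sec:border}

\subsection{Replacing the module \texorpdfstring{$B_i$}{Bi}}
For $i\geq1$, let $N_i(S)$ have a basis of the $i$-tuples of pairwise disjoint subsets of $S$, each with one or two elements. We place it in degree $i$. A map sends a tuple to the tuple of images if these are still disjoint, and to zero otherwise. This is a split module of width $\leq2i$.

\begin{lemma}\label{lem:replace}
In complexity $g\geq1$, the cohomology of $F(B_i)$ has excess $\geq0$. Its part of excess $0$ injects into $H(F(N_i))$.
\end{lemma}
\begin{proof}
The alternating sums of the maps induced by the standard cofaces give a complex of modules
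\[
0\to B_i\to\partial^1 B_i\to\partial^2B_i\to\cdots .
\]
It is exact on every nonempty set $S$. A contracting homotopy is induced by the map that sends the extra point $0$ to a fixed element of $S$ and renumbers the other extra points. In complexity $g\geq1$ the special vertex is not isolated, so the complexes $F(\partial^pB_i)$ resolve $F(B_i)$.

By Proposition \ref{prop:bound}, each $F(\partial^pB_i)$ has cohomology of excess $\geq0$. Hence so does $F(B_i)$, and its part of excess $0$ injects into $H(F(\partial^1 B_i))$.

Let $K\subset\partial^1 B_i$ be spanned by the monomials in the $\omega_{ab}$ in which two factors share an index. This is a split submodule of width $\leq2i-1$. By Proposition \ref{prop:bound}, $F(K)$ has no cohomology of excess $0$. So we may pass to $\partial^1 B_i/K$. This quotient has a basis of products of $i$ odd generators with disjoint index sets. It is therefore the direct summand of $N_i$ on which permutations of the $i$ entries act by the sign.
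\end{proof}

\subsection{The two remaining families}
In a graph of $Z(N_i)$ the hairs are grouped into $i$ numbered \emph{beads}, one for each entry of the tuple. An \emph{open} bead has two unordered hairs. A \emph{fused} bead $\beta$ has one hair, which we also call $\beta$. The operator $d_M$ is the sum over all ways of fusing one open bead. Fusing attaches the two hairs of the bead to a new trivalent plain vertex, whose third edge is the new hair. A \emph{loop} $\ell_\beta$ is an open bead $\beta$ whose two hairs are joined by an edge.

\begin{prop}\label{prop:border}
The complex $Z(N_i)$ has no cohomology of excess $0$ and complexity $g\geq2$.
\end{prop}
\begin{proof}
By Proposition \ref{prop:bound} we may assume that the inner weight is $0$. Let $\phi$ be a cocycle of excess $0$, and let $\phi_0$ be its part in which all beads are open.

The graphs with at least one fused bead form a subcomplex. It belongs to a split module of width $\leq2i-1$, so it has no cohomology of excess $0$. The quotient is the space of coinvariants of $Z^0(J)$, with $|J|=2i$, under exchanging the two hairs of each bead. Excess in this quotient equals defect in $Z^0(J)$.

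After subtracting a coboundary, we may therefore assume that $\phi_0$ is a combination of the cocycles in Proposition \ref{prop:zero}. They are of type (I) if $g=i$ and of type (II) if $g=i+1$. For other values of $g$ we may take $\phi_0=0$. It suffices to show that $\phi_0=0$ in every case, since $\phi$ is then exact in the subcomplex. Note that
\begin{equation}\label{eq:normal}
\text{no graph in $\phi_0$ has an $\ep$-leg attached to an internal vertex.}
\end{equation}

Write $[X]$ for the coefficient of a graph $X$ in $\phi$. We read off linear equations from the vanishing of the coefficient of a test graph $\Gamma$ in $d\phi$. The graph $\Gamma$ can occur in $dX$ only if $X$ is a \emph{predecessor} of $\Gamma$, meaning that $X$ arises from $\Gamma$ in one of the following ways:
\begin{itemize}
\item contracting an edge between two internal vertices;
\item deleting an internal vertex together with an $\ep$-leg or a tadpole at it, so that its other half-edges become $\ep$-legs;
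\item undoing the fusion of a bead whose hair is attached to a trivalent vertex.
\end{itemize}
Each test graph below occurs with coefficient $\pm1$ in the differential of the first predecessor listed. It has no odd automorphism unless that predecessor has one. So the coefficient of the first predecessor vanishes as soon as those of the others do. Components common to a test graph and all its predecessors are omitted from the notation.

\smallskip
\emph{Step 1. In each graph of $\phi_0$, every bead is a loop or has a hair in a component $t_a$ or $D_b$.}

Suppose that in a graph $X$ of $\phi_0$ the two hairs of a bead $\beta$ are joined by edges to hairs $p,q$ of other beads. Fuse $\beta$ to obtain a test graph containing $Y(\beta,p,q)$. In type (I) its only predecessor is $X$, so $[X]=0$.

In type (II) the test graph is $Y(\beta,p,q)\,t_aD_b$. Its predecessors are $X$ and $X'=Y(\beta,p,q)\,t_at_b$. The test graph $Y(\beta,p,q)\,Y(a,b,\ep)$ has as predecessors $X'$ and one graph excluded by \eqref{eq:normal}. Hence $[X']=0$, and so $[X]=0$.

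\smallskip
\emph{Step 2. Type (I).}

By Step 1 all beads are loops, and there are $i=g\geq2$ of them. We leave all but the first two untouched. Let $X_{12}$ be the graph in which bead $2$ is fused and bead $1$ is open, with one hair joined by an edge to the hair $2$ and the other hair in a component $t_a$. Define $X_{21}$ symmetrically. We use the following test graphs in turn.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|l}
test graph & predecessors & conclusion\\\hline
$X_{12}$ with $t_a$ replaced by $D_a$ & $X_{12}$ & $[X_{12}]=0$, and likewise $[X_{21}]=0$\\
$Y(1,2,\ep)$ & $t_1t_2$, \ $X_{12}$, \ $X_{21}$ & $[t_1t_2]=0$\\
$t_1D_2$ & $t_1\ell_2$, \ $t_1t_2$ & $[t_1\ell_2]=0$\\
$D_1\ell_2$ & $\ell_1\ell_2$, \ $t_1\ell_2$ & $[\ell_1\ell_2]=0$
\end{tabular}
\end{center}
Thus $\phi_0=0$.

\smallskip
\emph{Step 3. Type (II).}

If $a$ and $b$ are the two hairs of one bead, then $t_aD_b-t_bD_a$ vanishes in the coinvariants. By Step 1, every remaining graph $X$ of $\phi_0$ has the following form. A bead $\beta$ has one hair in $t_a$, a second bead has one hair in $D_b$, and all other beads are loops. The other hair of $\beta$ is joined by an edge to the other hair $p$ of the second bead. Put
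\[
X_1=t_\beta t_pD_b,\qquad X_2=Y(\beta,p,\ep)\,t_b .
\]

The test graph $t_\beta D_pD_b$ is nonzero, since exchanging $p$ and $b$ is an even permutation of its edges. Its only predecessor is $X_1$. Hence $[X_1]=0$.

Next, join the two $\ep$-legs of $X_2$ at a new vertex with a new $\ep$-leg. The resulting tree has three predecessors. The first is $X_2$. The second has a four-valent vertex with ends $\beta,p,b,\ep$, and is zero because exchanging $p$ and $b$ is an odd automorphism. The third comes from undoing the fusion of $\beta$, and is excluded by \eqref{eq:normal}. Hence $[X_2]=0$.

Finally, the test graph $Y(\beta,p,\ep)\,D_b$ has the predecessors $X$, $X_1$ and $X_2$. Hence $[X]=0$, and again $\phi_0=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $g\geq2$ and $i\geq1$. By Propositions \ref{prop:move} and \ref{prop:border}, the complex $F(N_i)$ has no cohomology of complexity $g$ and excess $0$. By Lemma \ref{lem:replace}, the complex $F(B_i)$ has none of complexity $g$ and excess $\leq0$. Lemma \ref{lem:retract} finishes the proof. \hfill\qed

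\subsection{Proofs of Corollaries \ref{cor:hbdy} and \ref{cor:dim}}
By Theorems \ref{thm:duality} and \ref{thm:main}, for $k\leq2g$ we have
\[
H_{6g-6-k}(\HMod_g)\cong H^k\big(\Feyn(\Com^*)(\!(g,0)\!)\big).
\]
The right-hand side is the cohomology of Kontsevich's graph complex $\mathsf{GC}_2$ in loop order $g$ and degree $k-2g$. By Willwacher's theorem \cite[Theorem 1.1]{W1}, it vanishes for $k<2g$ and equals $(\grt_1)_g$ for $k=2g$. This proves parts (1) and (2) of Corollary \ref{cor:hbdy}.

Hainaut and Petersen \cite[Section 1.3]{HP} show that the injection $(\grt_1)_g\to H_{4g-6}(\Mod_g)$ of \cite{CGP} factors through $H_{4g-6}(\HMod_g)$. By part (2), the first map in this factorization is an isomorphism for dimension reasons. Part (3) follows.

For Corollary \ref{cor:dim}, put $a_g=\dim(\grt_1)_g$. By \cite{Br,OAI}, the enveloping algebra of $\grt_1$ is free on one generator in each odd degree $\geq3$. The Poincar\'e--Birkhoff--Witt theorem gives
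\[
\prod_{g}(1-x^g)^{-a_g}=\frac{1-x^2}{1-x^2-x^3}.
\]
We have $-\log(1-x^2-x^3)=\sum_{d\geq1}P_d\,x^d/d$. Taking logarithms and applying M\"obius inversion yields the formula for $g\geq3$, since the numerator $1-x^2$ affects only $a_2$. \hfill\qed

\end{document}
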